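\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{bigtheo}{Theorem}
\renewcommand{\thebigtheo}{\Alph{bigtheo}}
\newtheorem{lema}{Lemma}[section]
\newtheorem{prop}[lema]{Proposition}
\newtheorem{defi}[lema]{Definition}
\newtheorem{rema}[lema]{Remark}
\newtheorem{exam}[lema]{Example}
\newtheorem{problem}[lema]{Problem}
\newtheorem{hyp}[lema]{Hypothesis}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}

\title[The tangential center problem]{The tangential center problem\\ for arbitrary polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F\in\C[x,y]$ and let $\gamma(t)$ be a family of cycles on the curves $F=t$. The tangential center problem asks which polynomial one-forms $\omega$ have identically zero integral along $\gamma(t)$. The answer was known for generic $F$ and for some special families.

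We solve the problem at every Morse point of every polynomial $F$. The integral vanishes if and only if, up to a relatively exact form, $\omega$ is a finite sum of pull-backs by algebraic maps which preserve $F$ and send the Morse point to regular points. The same mechanism gives all solutions on arbitrary cycles when $F$ and $\omega$ have algebraic coefficients. For Morse polynomials transversal to the line at infinity, we compute the solutions of degree less than $\deg F$ by linear algebra on the critical points.

A real Hamiltonian of degree six shows that the algebraic maps cannot be replaced by rational ones, even if Darboux forms are allowed.
\end{abstract}

\subjclass[2020]{34C07, 34C08, 14D07, 14K20}
\keywords{Abelian integrals, tangential center problem, monodromy problem, composition condition}

\maketitle

\section{Introduction}

Poincar\'e's \emph{center-focus problem} asks what forces the orbits around a singular point of a planar polynomial vector field to close up. The usual explanations are a first integral of Darboux type, or a map which folds the plane and sends the center to a regular point (see \cite{CS}).

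Near a Hamiltonian system the question can be linearized. Let $\gamma(t)\subset F^{-1}(t)$ be closed orbits of $dF=0$. The displacement map of $dF+\epsilon\omega=0$ equals $-\epsilon I(t)+o(\epsilon)$, where
\[
I(t)=\int_{\gamma(t)}\omega .
\]
So the orbits stay closed to first order exactly when this abelian integral is zero. This leads to two problems, posed in \cite{CM} and \cite{ABM2}.

\begin{problem}\label{p1}{\bf Tangential center problem.}
For $F\in\C[x,y]$ and a continuous family of cycles $\gamma(t)\subset F^{-1}(t)$, describe the polynomial forms $\omega$ with $I\equiv0$.
\end{problem}

\begin{problem}\label{p2}{\bf Monodromy problem.}
Describe the subspace of $H_1(F^{-1}(t),\Q)$ spanned by the monodromy orbit of $\gamma(t)$. When is it the whole space?
\end{problem}

The main case is that of a center, where $\gamma(t)$ vanishes at a Morse point of $F$. For generic $F$, Ilyashenko \cite{I} showed that the orbit spans everything and that the only solutions are the relatively exact forms $dR+G\,dF$. Christopher and Marde\v si\'c \cite{CM} solved both problems at Morse points of $F=y^2+f(x)$, where the other solutions come from decompositions of $f$. Arbitrary cycles of these Hamiltonians lead to the analogous problem on zero-cycles. It was studied by \'Alvarez, Bravo and Marde\v si\'c \cite{ABM,ABM2} and solved by Gavrilov and Pakovich \cite{GP}. These works rest on the theorem of Pakovich and Muzychuk \cite{PM} that every solution of the polynomial moment problem is a \emph{sum} of composition solutions.

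Other known cases include products of lines \cite{Mo}, certain products of polynomials \cite{PH}, certain pull-backs \cite{Z} and certain sums $f(x)+g(y)$ \cite{LG,LV}. The recent paper \cite{ABCR} treats cubic Hamiltonians and a family of quartic ones, and records the general problem as open.

In this paper we solve both problems at Morse points with no hypothesis on $F$ (Theorem~\ref{tA}). The answer has the same shape as the theorem of Pakovich and Muzychuk: every solution is a sum of compositions. However, the inner functions must be allowed to be algebraic. Theorem~\ref{tB} extends this to arbitrary cycles under any one of three conditions, for instance that the coefficients are algebraic numbers. Theorem~\ref{tC} makes the answer explicit for Morse polynomials transversal to the line at infinity. Theorem~\ref{tD} exhibits a tangential center which is not a sum of rational pull-backs and Darboux forms.

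We do not compute the monodromy group. The argument has three steps:
\begin{description}
\item[(i)] The orbit of a Morse vanishing cycle spans a mixed Hodge substructure.
\item[(ii)] It is therefore the kernel, in homology, of a map from the level curve to a commutative algebraic group.
\item[(iii)] The Jacobi inversion problem in this group has a solution which stays holomorphic at the Morse point. This solution provides the compositions.
\end{description}

The tools in (i) are due to Deligne \cite{D2} and Steenbrink and Zucker \cite{SZ}. Lemma~\ref{rigid} is essentially in \cite[\S4.4]{D2}, and Proposition~\ref{orbit} is close to Manin's theorem of the kernel. The principle that a period vanishes only for a geometric reason is established for a single curve over $\overline\Q$ by Huber and W\"ustholz \cite{HW}, whose result we use. Ayoub \cite{Ay} proved a version for families, in terms of Stokes' formula in many variables.

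Two things are not done here. We do not treat the higher order terms of the displacement map. Also, on general cycles and with transcendental coefficients there are further solutions, which come from numerical relations between periods. We give one in Example~\ref{quartic}, but we do not classify them.

\section{Main results}

We assume that the generic level curve $X_t=F^{-1}(t)$ is connected, and we represent cycles by loops. For a family of loops this is no restriction: write $F=u\circ F_1$, where $F_1$ has connected generic level curves, and replace $F$ by $F_1$. A Morse point of $F$ is a Morse point of $F_1$ at which $u'\circ F_1\ne0$.

Let $\bar X_t$ be the smooth completion of $X_t$. Let $\Sigma\subset\C$ be a finite set outside which the pairs $(\bar X_t,X_t)$ form a locally trivial family, and put $\Gamma=\pi_1(\C\setminus\Sigma)$. We denote by $V\subset H_1(X_t,\Q)$ the span of the $\Gamma$-orbit of $\gamma(t)$. By analytic continuation, $I\equiv0$ if and only if $\omega$ vanishes on $V$.

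We say that a function is \emph{algebraic along} a loop $\gamma$ if it is a holomorphic germ at the initial point of $\gamma$, is algebraic over $\C(x,y)$, and returns to itself after holomorphic continuation along $\gamma$.

\begin{defi}\label{comp}
A \emph{composition form} on $\gamma$ is a form $A(F,W)\,dW$, where $W$ is algebraic along $\gamma$ and $A$ is an algebraic function holomorphic on a bidisc which contains the loop $(F,W)(\gamma)$. We say that $\omega$ satisfies the \emph{algebraic composition condition} on $\gamma$ if
\begin{equation}\label{acc}
\omega=\sum_{i=1}^{g}A_i(F,W_i)\,dW_i+dR+G\,dF,
\end{equation}
where the terms of the sum are composition forms and $R,G$ are algebraic along $\gamma$.
\end{defi}

By Cauchy's theorem, \eqref{acc} implies $I\equiv0$. The familiar solutions are of this kind. If $F$ and $\omega$ are pull-backs by a fold which sends the center to a regular point, then $W$ is a coordinate on the target. If $f$ is a factor of $F-c$ which does not vanish at the center, then the Darboux form $(F-c)\,df/f$ is a composition form with $W=f$.

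A \emph{semi-abelian variety} is an extension of an abelian variety by a torus $(\C^*)^k$. By an \emph{algebraic family} we mean a family defined over a finite cover of a Zariski open subset of the $t$-line.

\begin{bigtheo}\label{tA}
Let $p$ be a Morse point of $F\in\C[x,y]$ and let $\gamma(t)$ be its vanishing cycle. There exist integers $g\ge0$, $n\ge1$ and germs of holomorphic algebraic maps $\Phi_1,\dots,\Phi_g\colon(\C^2,p)\to\C^2$, with
\[
F\circ\Phi_i=F,\qquad dF(\Phi_i(p))\neq0,
\]
such that for every polynomial form $\omega$ the following are equivalent:
\begin{enumerate}
\item $\int_{\gamma(t)}\omega\equiv0$.
\item There are algebraic functions $R,G$, holomorphic at $p$, such that
\begin{equation}\label{main}
\omega=n\,(\Phi_1^*\omega+\dots+\Phi_g^*\omega)+dR+G\,dF.
\end{equation}
\item $\omega$ satisfies the algebraic composition condition on the small cycles $\gamma(t)$.
\end{enumerate}
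Moreover, there is an algebraic family of maps $\varphi_t\colon X_t\to\cG_t$ to semi-abelian varieties of dimension $g$ such that the sequence
\begin{equation}\label{seq}
0\to V\to H_1(X_t,\Q)\xrightarrow{\ \varphi_{t*}\ }H_1(\cG_t,\Q)\to0
\end{equation}
is exact. In particular, the orbit of $\gamma(t)$ spans the homology if and only if $g=0$.
\end{bigtheo}

\begin{rema}
The geometric idea is the following. Near $p$, the map $\varphi_t$ has a single-valued logarithm, because it kills $\gamma(t)$. We can therefore divide the point $\varphi_t(P)$ by $n$ and write the result, up to a translation, as $\varphi_t(Q_1)+\dots+\varphi_t(Q_g)$ with points $Q_i\in X_t$ which stay away from $p$. Then $\Phi_i(P)=Q_i$, and \eqref{main} is Abel's addition theorem. When $\cG_t$ is a torus, the solutions are of Darboux type. When it is the Jacobian of a quotient curve of $X_t$, they are ordinary pull-backs.
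\end{rema}

We now consider other cycles. By \cite[4.2.6]{D2}, the $\Gamma$-module $\bar H=H_1(\bar X_t,\Q)$ is semisimple. Write $\bar H=\bar H^u\oplus\bar H^f$, where $\bar H^u$ is the sum of the irreducible submodules on which some local monodromy has infinite order, and $\bar H^f$ is the sum of the others. We say that $\gamma$ is \emph{of unipotent type} if its class $\bar\gamma\in\bar H$ lies in $\bar H^u$.

\begin{hyp}\label{M}
The degree of $F$ is $d\ge3$, its leading form $F_d$ has no multiple factor, and all its critical points are Morse points. Critical values may coincide in any way.
\end{hyp}

\begin{bigtheo}\label{tB}
Let $\gamma(t)$ be any continuous family of loops. Assume one of the following:
\begin{enumerate}
\item $\gamma$ is of unipotent type.
\item $F$ satisfies Hypothesis~\ref{M}.
\item The coefficients of $F$ and $\omega$ are algebraic numbers.
\end{enumerate}
Then $\int_{\gamma(t)}\omega\equiv0$ if and only if $\omega$ satisfies the algebraic composition condition on $\gamma(t)$ for generic $t$. The functions $W_i$ can be chosen independently of $\omega$. In cases (1) and (2) there is also an exact sequence \eqref{seq}.
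\end{bigtheo}

Under Hypothesis~\ref{M}, the solutions can be computed without any integration or monodromy. Let $P_j$ be the space of polynomials of degree at most $j$. For each critical value $c$, put
\[
\beta_c(h,k)=\sum_{dF(q)=0,\ F(q)=c}\frac{h(q)\,k(q)}{\Hess F(q)},
\]
where $\Hess F$ is the Hessian determinant. A pair $(e,e')$ of linear maps $P_{d-3}\to P_{d-3}$ is \emph{admissible} if neither map raises degrees and
\[
\beta_c(eh,k)=\beta_c(h,e'k)\quad\text{for all } c \text{ and all } h,k\in P_{d-3}.
\]
Given a critical point $p$, let $K\subset P_{d-3}$ be the intersection of the kernels of $e'$, over all admissible pairs such that $(eh)(p)=0$ for every $h$. Put
\[
L=\{h\in P_{d-2}:\ h(p)=0,\ \beta_c(h,k)=0\text{ for all $c$ and all }k\in K\}.
\]
Both spaces are obtained by solving linear equations.

\begin{bigtheo}\label{tC}
Assume Hypothesis~\ref{M} and let $\gamma(t)$ vanish at $p$. Let $\deg\omega\le d-1$ and $d\omega=h\,dx\wedge dy$. Then $\int_{\gamma(t)}\omega\equiv0$ if and only if $h\in L$. Moreover, the number $g$ in \eqref{seq} equals $\dim L$.
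\end{bigtheo}

Our last result shows that algebraic functions are needed in Theorem~\ref{tA}. With $r=2\sqrt5$, define on $\C^3$
\begin{gather*}
s=2xy+10-5z^2+r(z^2-1),\qquad m=2x\bigl(xy+r(z^2-1)\bigr),\\
\tilde F=m^2+sy^2-(z^5+10z^3s+5zs^2-20z^3-60zs+80z),\qquad
\tilde\omega=m\,dz+\tfrac12\,y\,ds .
\end{gather*}

\begin{bigtheo}\label{tD}
Let $a,b,c$ be small real numbers, algebraically independent over $\Q$. Let $F$ and $\omega$ be the restrictions of $\tilde F$ and $\tilde\omega$ to the plane $z=ax+by+c$. They have degrees $6$ and $3$, and:
\begin{enumerate}
\item $F$ has a nondegenerate minimum near the origin, and the integral of $\omega$ along the surrounding ovals is identically zero.
\item For very general $t$, the curve $\bar X_t$ has genus $10$ and has no map of degree greater than one onto a curve of positive genus.
\item $\omega$ is not a sum of forms of the following kinds: $dR+G\,dF$ with $R,G$ algebraic; $\phi(F)\,\theta$ with $\phi$ algebraic and $\theta$ a closed algebraic form; pull-backs of rational forms by rational maps of degree greater than one through which $F$ factors.
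\end{enumerate}
\end{bigtheo}

Here the solution comes from an abelian surface which contains a birational image of the level curve. A similar phenomenon for cyclic covers of the plane appears in \cite{ACL}.

We end this section with two examples.

\begin{exam}
Let $F=xy(1-x-y)$ and $p=(\frac13,\frac13)$. Then $K=P_0$. The three saddles lie on one level, have equal Hessians, and have barycenter $p$. Hence $L=\{h\in P_1: h(p)=0\}$ and $g=2$. The corresponding solutions are $F\,dx/x$ and $F\,dy/y$, and $\cG_t=(\C^*)^2$ up to isogeny.
\end{exam}

\begin{exam}\label{quartic}
The hypotheses of Theorem~\ref{tB} cannot all be dropped. Let $F=x^4+y^4$ and let $\gamma(t)$ be the real oval. Then $\int_\gamma x\,dy=c_1t^{1/2}$ and $\int_\gamma x^3y^2dy=c_2t^{3/2}$ with $c_1,c_2>0$. So $\omega=c_1x^3y^2dy-c_2Fx\,dy$ has $I\equiv0$.

Suppose that \eqref{acc} holds, and fix a generic $t$. Let $\pi\colon X'\to X_t$ be the Riemann surface of the functions in \eqref{acc}, with their poles removed. The loop $\gamma$ lifts to $X'$. The lift is contracted by the maps $\psi_i$ from $X'$ to the Riemann surfaces of the functions $A_i(t,\cdot)$, also with poles removed. So $\omega$ vanishes on $\pi_*(\bigcap\ker\psi_{i*})$, a mixed Hodge substructure containing $\gamma$.

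But the classes of $x\,dy$ and $x^3y^2dy$ span two conjugate eigenspaces of the group $(x,y)\mapsto(i^jx,i^ky)$. Together these form a direct summand of $H^1(X_t)$ which is an irreducible rational Hodge structure of rank two. The cycle $\gamma$ is nonzero on this summand, and $\omega$ is a nonzero element of it. This is a contradiction.
\end{exam}

\section{Structure of the space of solutions}

Put $H=H_1(X_t,\Q)$. There is an exact sequence $0\to\cW\to H\to\bar H\to0$, where $\cW$ is spanned by loops around the punctures. The group $\Gamma$ acts on $\cW$ through a finite quotient. The mixed Hodge structure of $H$ gives a splitting
\begin{equation}\label{split}
H_\C=\cW_\C\oplus\mathcal F^0\oplus\overline{\mathcal F^0}
\end{equation}
into types $(-1,-1)$, $(0,-1)$ and $(-1,0)$, which depends continuously on $t$.

We call a subspace of $H$ \emph{Hodge} if it is a mixed Hodge substructure. This means that its complexification is stable under the three projections in \eqref{split}. Let $J_t$ be the generalized Jacobian of $X_t$, a semi-abelian variety with $H_1(J_t,\Q)=H$. By \cite[10.1.3]{D3}, the Hodge subspaces are exactly the homology groups of the connected algebraic subgroups of $J_t$.

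We use the following published results.
\begin{description}
\item[(F1)] For a smooth projective family, the monodromy on $H^1$ is semisimple, and its Zariski closure has semisimple identity component. The invariant classes come from $H^1$ of any smooth compactification of the total space \cite[4.2.6, 4.2.9, 4.1.1]{D2}.
\item[(F2)] In an admissible variation of mixed Hodge structure on a curve, the invariant vectors form a mixed Hodge substructure of each fiber, which is independent of the fiber \cite[4.19]{SZ}. This applies to $H$, to its subquotient variations, and to the spaces $\Hom$ between them.
\item[(F3)] Let $J$ be a semi-abelian variety over $\overline\Q$, $\xi\in H^1_{dR}(J/\overline\Q)$ and $\delta\in H_1(J,\Q)$. If $\int_\delta\xi=0$, then $\delta$ comes from a connected algebraic subgroup on which $\xi$ restricts to zero. This is the subgroup theorem for $1$-motives \cite{HW}, a consequence of \cite{W}.
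\end{description}

\begin{lema}\label{rigid}
An endomorphism of $\bar H$ which commutes with $\Gamma$ and vanishes on $\bar H^f$ is a morphism of Hodge structures.
\end{lema}

\begin{proof}
By (F2), the algebra $E=\End_\Gamma(\bar H)$ is a Hodge structure independent of $t$, with types $(1,-1)$, $(0,0)$ and $(-1,1)$. The circle which defines this Hodge structure acts by algebra automorphisms. Being connected, it fixes the central idempotents, in particular the projection $\pi^u$ onto $\bar H^u$. So $\pi^uE$ is a Hodge substructure.

Let $\varepsilon\in\pi^uE_\C$ have type $(1,-1)$ or $(-1,1)$. Its image is a $\Gamma$-submodule of $\bar H^u_\C$ which lies in a single Hodge component for every $t$. The intersection form therefore gives it an invariant definite Hermitian form. Local monodromies are quasi-unipotent, so they have finite order on this image.

On the other hand, the complex constituents of an irreducible rational module are Galois conjugate. So every constituent of $\bar H^u_\C$ has a local monodromy of infinite order. Hence $\varepsilon=0$.
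\end{proof}

\begin{lema}\label{unip}
\begin{enumerate}
\item The vanishing cycle of a Morse point is of unipotent type.
\item Under Hypothesis~\ref{M}, $\bar H^f=0$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $S\supset\C^2$ be a smooth projective surface on which $F$ extends to a morphism to $\PP^1$.

(1) Put $t_0=F(p)$. Blow up points other than $p$ until the fiber over $t_0$ has normal crossings. After a suitable base change $t-t_0=\tau^k$, normalization and resolution, the family is semistable at $\tau=0$. The point $p$ is replaced by a chain of nodes, each with vanishing cycle $\pm\bar\gamma$.

Let $T$ be the monodromy around $t_0$, and let $\gamma_j$ be the vanishing cycles of all nodes of the semistable fiber. By the Picard-Lefschetz formula, $N=T^k-1$ is given by $N\delta=\pm\sum_j\langle\delta,\gamma_j\rangle\gamma_j$. Thus $\langle N\delta,\delta\rangle=\mp\sum_j\langle\delta,\gamma_j\rangle^2$, and $\ker N$ is the orthogonal complement of the $\gamma_j$. Comparing dimensions, we get
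\begin{equation}\label{imN}
\operatorname{im}N=\operatorname{span}(\gamma_j).
\end{equation}
On $\bar H^f$ the operator $T^k$ is both unipotent and of finite order, so $N$ vanishes there. Hence $\bar\gamma\in\operatorname{im}N\subset\bar H^u$.

(2) The closures in $\PP^2$ of the level curves have only nodes. So the local monodromies at finite points are unipotent, and they act trivially on $\bar H^f$. They generate $\Gamma$. As $S$ is rational, $H^1(S)=0$, and (F1) gives $\bar H^f=0$.
\end{proof}

Let $\hat V$ be the smallest $\Gamma$-invariant subspace of $H$ which contains $\gamma$ and is Hodge for every $t\notin\Sigma$. Clearly $V\subset\hat V$.

\begin{prop}\label{orbit}
If $\gamma$ is of unipotent type, then $V=\hat V$.
\end{prop}

\begin{proof}
The image $\bar V$ of $V$ in $\bar H$ is a direct summand of $\bar H^u$. By Lemma~\ref{rigid} it is a Hodge substructure, so its preimage $V+\cW$ is Hodge. The subspace $V\cap\cW$ is Hodge too, since $\cW$ has a single type. Consider the variations
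\[
\cW'=\cW/(V\cap\cW)\ \subset\ H'=(V+\cW)/(V\cap\cW).
\]
As a $\Gamma$-module, $H'$ is the direct sum of $\cW'$ and $V/(V\cap\cW)$. Let $\rho\colon H'\to\cW'$ be the projection.

By (F2), $\Hom_\Gamma(H',\cW')$ is a mixed Hodge substructure of $\Hom(H',\cW')$. Restriction to $\cW'$ is a morphism from it to $\End(\cW')$, with kernel $\Hom_\Gamma(\bar V,\cW')$. This kernel is zero, because $\cW'$ has finite monodromy and no constituent of $\bar V$ does. Since $\End(\cW')$ has type $(0,0)$, so does $\Hom_\Gamma(H',\cW')$. Therefore $\rho$ is a morphism of mixed Hodge structures. Its kernel is $V/(V\cap\cW)$, so $V$ is Hodge.
\end{proof}

\begin{prop}\label{qbar}
If $F$ and $\omega$ have algebraic coefficients and $I\equiv0$, then $\omega$ vanishes on $\hat V$.
\end{prop}

\begin{proof}
Let $Z\subset H$ be the space of cycles along which the integral of $\omega$ is identically zero. It is $\Gamma$-invariant and contains $\gamma$.

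Let $t\notin\Sigma$ be algebraic. The Gauss-Manin derivatives $\nabla^j\omega$, $j\ge0$, give classes in $H^1_{dR}(X_t/\overline\Q)=H^1_{dR}(J_t/\overline\Q)$. By Taylor's formula, $Z$ is the intersection of their kernels in $H$. By (F3), each kernel is a sum of Hodge subspaces. So $Z$ is Hodge at $t$.

Stability under the projections in \eqref{split} is a closed condition on $t$, and algebraic numbers are dense. Hence $Z$ is Hodge for every $t$, and $\hat V\subset Z$.
\end{proof}

For a polynomial $h$, let $\varpi_h=h\,dx\wedge dy/dF$ be the Gelfand-Leray form on $X_t$.

\begin{lema}\label{group}
There is an algebraic family of maps $\varphi_t\colon X_t\to\cG_t$ to semi-abelian varieties such that $\varphi_{t*}$ is surjective on rational homology and has kernel $\hat V$. If $g=\dim\cG_t$, there are polynomials $h_1,\dots,h_g$ such that, for generic $t$, the forms $\varpi_{h_k}$ are the pull-backs of a basis of invariant forms on $\cG_t$.
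\end{lema}

\begin{proof}
Let $\mathbf k$ be a countable algebraically closed field containing the coefficients of $F$, and let $t_*\notin\mathbf k$. The connected subgroup of $J_{t_*}$ with homology $\hat V$ is defined over $\overline{\mathbf k(t_*)}$, since connected subgroups of a semi-abelian variety are rigid. So it extends to an algebraic family of subgroups. Their homology is locally constant, hence equal to $\hat V$. Let $\cG_t$ be the quotient of $J_t$ by this subgroup, and let $\varphi_t$ be induced by the Abel-Jacobi map.

The pull-backs of invariant forms are the regular forms on $X_t$ which have at most simple poles at the punctures and vanish on $\hat V$. This space varies algebraically. It is a single-valued function of $t$, because $\hat V$ is $\Gamma$-invariant. So it has a basis over $\C(t)$, and we clear denominators.
\end{proof}

\section{Proof of Theorems~\ref{tA} and \ref{tB}}

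Let $p$ be a Morse point and $t_0=F(p)$. Take coordinates with $F-t_0=\xi\zeta$, and a domain $U=\{|\xi|,|\zeta|<\rho,\ |\xi\zeta|<\rho'\}$. We shall decrease $\rho'$ when necessary. For $t\neq t_0$, the set $X_t\cap U$ is an annulus with core $\gamma(t)$.

\begin{lema}\label{local}
If $\Omega$ is a holomorphic two-form on $U$ with $\int_{\gamma(t)}\Omega/dF\equiv0$, then $\Omega=dF\wedge d\ell$ with $\ell$ holomorphic on $U$. If $\omega_0$ is a holomorphic one-form on $U$ with $\int_{\gamma(t)}\omega_0\equiv0$, then $\omega_0=dR+G\,dF$ with $R,G$ holomorphic on $U$.
\end{lema}

\begin{proof}
Write $\Omega=\sum c_{jk}\xi^j\zeta^k\,d\xi\wedge d\zeta$. The hypothesis says that $c_{jj}=0$ for all $j$. Take $\ell=\sum_{j\ne k}c_{jk}\xi^j\zeta^k/(k-j)$. For the second claim, apply the first to $\Omega=d\omega_0$. Then $\omega_0+\ell\,dF$ is closed, hence exact.
\end{proof}

By a \emph{section} we mean a holomorphic algebraic germ $q\colon(\C,t_0)\to U$ with $F(q(t))=t$. The point $q(t_0)$ is then a regular point of $F$. Every line transversal to $F^{-1}(t_0)$ at a regular point in $U$ gives a section.

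The next lemma prevents the inversion problem from degenerating on the critical level. Let $h=(h_1,\dots,h_g)$ be the column vector of Lemma~\ref{group}.

\begin{lema}\label{basis}
There are sections $q_1,\dots,q_g$ such that the matrix $M(t)$ with columns $h(q_i(t))$ is invertible for $t\ne t_0$ near $t_0$, and $\tilde h=M(F)^{-1}h$ is holomorphic on $U$ for small $\rho'$.
\end{lema}

\begin{proof}
Sections fill an open subset of $U$, and the $h_k$ are linearly independent on the irreducible curve $X_t$. So the vectors $h(q(t))$ span a space of dimension $g$ over the field of meromorphic germs at $t_0$. Among the $g$-tuples of sections with $\det M\not\equiv0$, choose one for which the order of $\det M$ at $t_0$ is minimal.

Let $q$ be any section. By Cramer's rule, each component of $\tilde h(q(t))$ is the quotient of the determinant of another $g$-tuple by $\det M$. By minimality it is holomorphic at $t_0$. The only possible poles of $\tilde h$ are along the two branches of $\xi\zeta=0$. Such a pole would give a pole on a section through a generic point of the branch. So there is none.
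\end{proof}

\begin{proof}[Proof of Theorem~\ref{tA}]
By Lemma~\ref{unip} and Proposition~\ref{orbit}, $V=\hat V$. So Lemma~\ref{group} gives \eqref{seq}.

\smallskip
\emph{Construction of the maps.} If $g=0$ there is nothing to construct. Otherwise, take $q_i$ and $\tilde h$ as in Lemma~\ref{basis}. The forms $\tilde h_k\,dx\wedge dy/dF$ vanish on $\gamma(t)$. By Lemma~\ref{local}, there is a holomorphic map $\ell\colon U\to\C^g$ whose differential along the level curves is $\tilde h\,dx\wedge dy/dF$. Consider the following equations for points $Q_i$ near $q_i(t_0)$:
\begin{equation}\label{jacobi}
\sum_{i=1}^g\bigl(\ell(Q_i)-\ell(q_i(t))\bigr)=\frac1n\bigl(\ell(P)-\ell(q_1(t))\bigr),\qquad F(Q_i)=F(P)=t.
\end{equation}
We have $\tilde h_k(q_i(t))=\delta_{ki}$, also for $t=t_0$. So the derivative of the left side along the level curves is invertible at $Q_i=q_i(t_0)$. For large $n$, the right side is uniformly small on a neighborhood of $p$. By the implicit function theorem, \eqref{jacobi} has a unique holomorphic solution $Q_i=\Phi_i(P)$ there, with $\Phi_i(P)$ close to the regular point $q_i(t_0)$.

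For generic $t$, the map $\ell$ is, up to a constant, a logarithm of $\varphi_t$ on the connected set $X_t\cap U$. Multiplying \eqref{jacobi} by $n$ and applying the exponential map of $\cG_t$, we get
\begin{equation}\label{abel}
n\sum_{i=1}^g\bigl(\varphi_t(Q_i)-\varphi_t(q_i(t))\bigr)=\varphi_t(P)-\varphi_t(q_1(t)).
\end{equation}
This is an algebraic equation. For generic $P$, the point $(\Phi_i(P))_i$ is an isolated solution of it in $X_t^g$, because the derivative is invertible. Hence the $\Phi_i$ are algebraic.

\smallskip
(1)$\Rightarrow$(2). Put $\omega_0=\omega-n\sum\Phi_i^*\omega$. Take a finite cover of $\C^2$ on which the $\Phi_i$ and the data in \eqref{abel} are rational. For generic $t$, let $X'$ be a component of its fiber, with finitely many points removed so that the projection $\pi$ and the $\Phi_i$ are morphisms $X'\to X_t$.

By \eqref{abel}, the map $\varphi_t\circ\pi-n\sum\varphi_t\circ\Phi_i$ is constant. So for every cycle $\delta$ of $X'$,
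\[
\pi_*\delta-n\sum\Phi_{i*}\delta\ \in\ \ker\varphi_{t*}=\hat V .
\]
Since $\omega$ vanishes on $\hat V$, all periods of $\omega_0$ on $X'$ are zero. Relative algebraic de Rham cohomology is generically a vector bundle, so $\omega_0$ is exact on the generic fiber. That is, there is an algebraic function $R'$ with $\omega_0=dR'$ along the level curves.

Each loop $\Phi_i(\gamma(t))$ lies in a small disc of $X_t$, so $\int_{\gamma(t)}\omega_0\equiv0$. By Lemma~\ref{local}, $\omega_0=dR+G\,dF$ with $R,G$ holomorphic near $p$. Choose a generic section $q$ in this neighborhood. Subtracting a function of $F$ from $R$, we may assume that $R$ vanishes on $q$. Then $R=R'-R'(q(F))$ is algebraic, and so is $G=(\omega_0-dR)/dF$.

\smallskip
(2)$\Rightarrow$(3). Near $\Phi_i(p)$, the pair $(F,w)$ is a system of coordinates, where $w$ is $x$ or $y$. On a bidisc in these coordinates, $n\omega=A_i(F,w)\,dw+B_i(F,w)\,dF$ with $A_i,B_i$ holomorphic and algebraic. Take $W_i=w\circ\Phi_i$.

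\smallskip
(3)$\Rightarrow$(1) is Cauchy's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
By Lemma~\ref{unip}, case (2) is contained in case (1). In case (1) we have $V=\hat V$, and Lemma~\ref{group} gives \eqref{seq}. Assume $I\equiv0$. By Propositions~\ref{orbit} and \ref{qbar}, in all three cases $\omega$ vanishes on $\hat V$.

Fix a generic value $t_1$. Choose holomorphic algebraic germs $q_i(t)\in X_t$ at $t_1$, close to the initial point of $\gamma(t_1)$, such that $\det(h_k(q_i(t_1)))\ne0$. Let $\ell$ be the primitive of $(\varpi_{h_k})_k$ along the level curves which vanishes on $q_1$. Since $\gamma\in\hat V$, it is single-valued along $\gamma(t_1)$. It is also bounded near this compact loop.

So for large $n$, equation \eqref{jacobi} defines maps $\Phi_i$ which are holomorphic and single-valued along $\gamma(t_1)$. They take values in small coordinate bidiscs around the points $q_i(t_1)$, and they do not depend on $\omega$. As in the previous proof, they are algebraic, and $\omega_0=\omega-n\sum\Phi_i^*\omega$ has an algebraic primitive along the level curves.

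The form $\omega_0$ is holomorphic along $\gamma(t_1)$ and has zero integral on $\gamma(t)$. So its primitive $R$, normalized to vanish on a generic algebraic section, is algebraic along $\gamma(t_1)$. Since $dF\neq0$ on this loop, the same is true of $G=(\omega_0-dR)/dF$. This gives \eqref{main}, and then \eqref{acc} as before. The converse is Cauchy's theorem.
\end{proof}

\section{Solution for Morse polynomials transversal to infinity}

In this section we prove Theorem~\ref{tC}. We assume Hypothesis~\ref{M} and use complex coefficients. The set $\Sigma$ consists of the critical values.

The map $h\mapsto\varpi_h$ identifies $P_{d-2}$ with the forms on $\bar X_t$ having at most simple poles at the punctures, and $P_{d-3}$ with $H^{1,0}\subset\bar H^1=H^1(\bar X_t)$. For $h\in P_{d-2}$, the residues of $\varpi_h$ do not depend on $t$, so $\nabla\varpi_h\in\bar H^1$. We recall three standard facts. Estimates on periods are understood in sectors.
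\begin{description}
\item[(a)] Near $c\in\Sigma$, the period of $\varpi_h$ on a cycle $\delta$ is a holomorphic function plus
\[
\pm\frac{\log(t-c)}{2\pi i}\sum_{q}\langle\delta,\gamma_q\rangle\int_{\gamma_q}\varpi_h .
\]
Here $q$ runs over the critical points on the level $c$, and $\gamma_q$ is the vanishing cycle of $q$. The integral over $\gamma_q$ is holomorphic at $c$, with value $\pm2\pi i\,h(q)/\sqrt{-\Hess F(q)}$.
\item[(b)] If $h$ is homogeneous of degree $j$, the periods of $t^{1-(j+2)/d}\varpi_h$ are holomorphic in $t^{-1/d}$ at infinity. They tend to the periods of the corresponding form on the curve $F_d=1$.
\item[(c)] The space $P_{d-3}$ is the space of sections of the dualizing sheaf of the projective nodal curve $F=c$. Their residues at the nodes are constrained only by the residue theorem on each component. So a combination of the $\gamma_q$ on which the periods of all $\varpi_k$, $k\in P_{d-3}$, tend to zero is zero in $H_1(\bar X_t)$.
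\end{description}

\begin{lema}\label{liouville}
Let $k\colon\C\setminus\Sigma\to P_{d-3}$ be holomorphic. Assume that the periods of $\varpi_{k(t)}$ have at most logarithmic growth at $\Sigma$ and are $O(|t|^{(j+2)/d-1})$ at infinity, where $j\le d-2$. Then $k$ is a constant polynomial of degree at most $j$. In particular, $k=0$ if $j<0$.
\end{lema}

\begin{proof}
A section of the dualizing sheaf of a nodal curve is determined by its periods on loops which avoid the nodes. So $k$ has logarithmic growth at $\Sigma$, and it extends to an entire function. By (b), its homogeneous part of degree $i$ is $O(|t|^{(j-i)/d})$, and $(j-i)/d<1$. Apply Liouville's theorem.
\end{proof}

\begin{lema}\label{KS}
There is a constant $\kappa\ne0$ such that, for $h\in P_{d-2}$ and $k\in P_{d-3}$,
\[
\langle\nabla\varpi_h,\varpi_k\rangle=\kappa\sum_{c\in\Sigma}\frac{\beta_c(h,k)}{t-c}.
\]
\end{lema}

\begin{proof}
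The cup product on the left is single-valued and holomorphic outside $\Sigma$. By (b), it tends to zero at infinity. By (a), near $c$ it equals
\[
\frac{\pm1}{2\pi i(t-c)}\sum_q\int_{\gamma_q}\varpi_h\int_{\gamma_q}\varpi_k+O(\log^2|t-c|).
\]
So it is the sum of its principal parts, which are the stated ones.
\end{proof}

\begin{prop}\label{endo}
The admissible pairs are exactly the pairs $(\varepsilon,\varepsilon')$ restricted to $H^{1,0}=P_{d-3}$, where $\varepsilon$ is an endomorphism of $\bar H^1$ commuting with $\Gamma$ and $\varepsilon'$ is its adjoint for the cup product.
\end{prop}

\begin{proof}
Let $\varepsilon$ commute with $\Gamma$. By Lemmas~\ref{rigid} and \ref{unip}, it preserves $H^{1,0}$. The periods of $\varepsilon\varpi_h$ are constant combinations of those of $\varpi_h$. By Lemma~\ref{liouville}, $\varepsilon$ acts on $P_{d-3}$ by a constant map $e$ which does not raise degrees. The same holds for $\varepsilon'$. Since $\varepsilon$ commutes with $\nabla$, Lemma~\ref{KS} shows that the pair is admissible.

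For the converse we use the classical argument for the theorem of the fixed part (see \cite[\S7]{Sch}, \cite{Si}). Let $(e,e')$ be admissible. The cup product identifies $H^{0,1}$ with the dual of $H^{1,0}$, so $\varepsilon=e\oplus{}^te'$ is a holomorphic endomorphism of the graded Hodge bundle. Write the flat connection as $D'+\bar\partial+\theta+\theta^*$. Here $D'+\bar\partial$ is the Chern connection of the Hodge metric and $\theta\colon H^{1,0}\to H^{0,1}$ is induced by $\nabla$.

By Lemma~\ref{KS}, admissibility gives $[\theta,\varepsilon]=0$. Griffiths' curvature formula then shows that the Laplacian of $\|\varepsilon\|^2$ is a positive multiple of $\|D'\varepsilon\|^2+\|[\theta^*,\varepsilon]\|^2$, and that $\log\|\varepsilon\|$ is subharmonic.

Near $c\in\Sigma$, the Hodge norm on $P_{d-3}$ is bounded below and has at most logarithmic growth. So $\log\|\varepsilon\|\le\log\bigl|\log|t-c|\bigr|+O(1)$. At infinity, $\|\varepsilon\|$ is bounded, by (b) and because $e,e'$ do not raise degrees. Therefore $\log\|\varepsilon\|$ extends subharmonically to $\PP^1$ and is constant. Hence $D'\varepsilon=[\theta^*,\varepsilon]=0$, and $\varepsilon$ is flat.
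\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
Let $U_0\subset\bar H^1$ be the annihilator of $\bar V$, and let $U_1$ be its orthogonal complement for the cup product. Both are $\Gamma$-invariant Hodge substructures, and $\bar H^1=U_0\oplus U_1$.

\emph{We first show that $K=H^{1,0}\cap U_1$.} The space $U_0$ is the sum of the images of the flat endomorphisms $\varepsilon$ with ${}^t\varepsilon\,\bar\gamma=0$. So $U_1$ is the intersection of the kernels of their adjoints. For any flat $\varepsilon$, the cycle ${}^t\varepsilon\,\bar\gamma$ is a combination of the $\gamma_q$ on the level of $p$, by \eqref{imN}. By (a) and (c), it is zero if and only if $(eh)(p)=0$ for all $h\in P_{d-3}$. The claim follows from Proposition~\ref{endo}.

\emph{The criterion.} We have $I'=\int_\gamma\varpi_h$, and $I$ tends to zero at the critical value. So $I\equiv0$ if and only if $\int_\gamma\varpi_h\equiv0$. If this holds, then $h(p)=0$ by (a), and $\nabla\varpi_h\in U_0$. Lemma~\ref{KS} then gives $h\in L$.

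Conversely, let $h\in L$ and let $\sigma$ be the $U_1$-component of $\nabla\varpi_h$. By Lemma~\ref{KS}, $\sigma$ is orthogonal to $K$. So it is orthogonal to $H^{1,0}$, which means that $\sigma\in H^{1,0}$.

By (a), near $c$ we have $\sigma=\nu/(t-c)+O(\log|t-c|)$ for a flat class $\nu$. By \eqref{imN}, $\nu$ is Poincar\'e dual to a combination of the $\gamma_q$. Since $\langle\sigma,\varpi_k\rangle=0$ for all $k\in P_{d-3}$, fact (c) gives $\nu=0$. At infinity, the periods of $\sigma$ are $O(1/|t|)$. By Lemma~\ref{liouville}, $\sigma=0$. So $\nabla\varpi_h\in U_0$ and $\int_\gamma\varpi_h$ is constant. The constant is zero because $h(p)=0$.

\emph{The dimension.} Let $L_t$ be the space of $h\in P_{d-2}$ such that $\varpi_h$ vanishes on $V$ on the curve $X_t$. It has dimension $g$ and contains $L$. Take $h\in L_{t_1}$. Since $V$ is Hodge, the residues of the elements of $L_t$ form the annihilator of $V\cap\cW$, which does not depend on $t$. Also $P_{d-3}=(L_t\cap P_{d-3})\oplus K$. So there is a unique $k(t)\in K$ with $h+k(t)\in L_t$, and it is holomorphic in $t$.

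The class $\varpi_{k(t)}\in U_1$ is determined linearly by its periods on $V$, which are those of $-\varpi_h$. By Lemma~\ref{liouville}, $k$ is constant, hence equal to $k(t_1)=0$. So $h\in L_t$ for all $t$, and $h\in L$ by the criterion.
\end{proof}

\section{Proof of Theorem~\ref{tD}}

The polynomial $\tilde F$ comes from Mumford's coordinates \cite{Mu} on the Jacobians $\cA_t$ of the genus two curves
\[
C_t:\ v^2=f(u)+t,\qquad f(u)=u^5-20u^3+80u .
\]
Here $f$ is a rescaled Chebyshev polynomial; these curves are studied in \cite{TTV}. Put
\[
u_\pm=z\pm\sqrt s,\qquad v_\pm=m\pm y\sqrt s .
\]
Then $f(u_\pm)=f_0\pm\sqrt s\,f_1$, where $f_0$ is the bracket in the definition of $\tilde F$, and
\begin{align*}
f_1&=5z^4+10z^2s+s^2-60z^2-20s+80=(s+5z^2-10)^2-r^2(z^2-1)^2\\
&=2xy\,\bigl(2xy+2r(z^2-1)\bigr)=2my .
\end{align*}
It follows that
\begin{equation}\label{trace}
v_\pm^2-f(u_\pm)=\tilde F,\qquad \tilde\omega=\tfrac12\,(v_+du_++v_-du_-).
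\end{equation}
With $s_0=10-2\sqrt5>0$, the expansion at the origin is
\begin{equation}\label{taylor}
\tilde F=80(\sqrt5-1)\,z+80x^2+s_0y^2+O(3).
\end{equation}

Fix a small transcendental number $t$. Let $S\subset\PP^3$ be the closure of the surface $\tilde F=t$, and let $e_x,e_y$ be the points at infinity of the $x$-axis and the $y$-axis.

\begin{lema}\label{surface}
The surface $S$ is smooth outside $e_x,e_y$ and is birational to $\cA_t$. The abelian surface $\cA_t$ is simple.
\end{lema}

\begin{proof}
The affine part of $S$ is smooth, because the critical values of $\tilde F$ are algebraic. At a singular point at infinity, the homogeneous parts $\tilde F_6$ and $\tilde F_5$ both vanish. We have
\[
\tilde F_6=4x^2(xy+rz^2)^2,\qquad \tilde F_5=-z(z^4+10z^2s_2+5s_2^2),\qquad s_2=2xy+(r-5)z^2 .
\]
Where $\tilde F_6=0$, we get $s_2=(\pm r-5)z^2$ and $\tilde F_5=-(176\mp80\sqrt5)z^5$. So $z=0$ and $xy=0$. In particular, $S$ is irreducible.

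By \eqref{trace}, a point of $S$ gives an unordered pair of points of $C_t$. A general pair determines $z,s,y$, and then $x$, rationally. So $S$ is birational to the symmetric square of $C_t$, hence to $\cA_t$.

After rescaling, $C_t$ specializes to $v^2=u^5+1$ as $t\to\infty$. The Jacobian of this curve is simple, since it has complex multiplication by $\Q(e^{2\pi i/5})$, a field with no imaginary quadratic subfield. Hence $\cA_t$ is simple for transcendental $t$.
\end{proof}

The next lemma is the analogue, for the singular surface $S$, of a theorem of Ciliberto and van der Geer \cite{CG}. We give a direct proof.

\begin{lema}\label{simple}
A very general plane section $X$ of $S$ is a smooth sextic, and its Jacobian is isogenous to $\cA_t\times\mathcal B$, where $\mathcal B$ is simple of dimension $8$.
\end{lema}

\begin{proof}
The planes which avoid $e_x$ and $e_y$ are $y=\lambda x+\mu z+\nu$ with $\lambda\ne0$. They form a space $\Lambda=\C^*\times\C^2$. Those tangent to $S$ form an irreducible subvariety $\Delta$. By \eqref{taylor}, the Gauss map of $S$ has rank two near the origin, so $\Delta$ is a hypersurface. By biduality, its general point gives a section with one node.

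Outside $\Delta$, the sections are smooth sextics, of genus $10$. Put $\Pi=\pi_1(\Lambda\setminus\Delta)$. The vanishing cycles of $\Delta$ form one $\Pi$-orbit, up to sign. Their Picard-Lefschetz loops generate the kernel $\Pi_0$ of $\Pi\to\pi_1(\Lambda)=\Z$. Let $Y\subset H_1(X,\Q)$ be their span.

The group $\Pi$ acts on the annihilator $Y^\perp\subset H^1(X,\Q)$ through $\Z$. By (F1), it acts through a finite group, of order $k$ say. After the base change $\lambda=\lambda_1^k$, the total space of the family of sections is birational to $S\times\C^2$, as one sees by solving for $\nu$. By (F1) and Lemma~\ref{surface}, $\dim Y^\perp\le4$. The map $X\to\cA_t$ is not constant and $\cA_t$ is simple, so $H^1(\cA_t)$ injects into $H^1(X)$. Its classes are invariant. Thus $Y^\perp=H^1(\cA_t)$, and $Y=H_1(\mathcal B)$ for an abelian subvariety $\mathcal B$ of dimension $8$.

Join two vanishing cycles by an edge if their intersection number is nonzero. We claim that this graph is connected. The group $\Pi$ permutes its components transitively, and $\Pi_0$ preserves each of them. By \eqref{taylor}, the tangent planes near the origin are $z=\alpha x+\beta y+c(\alpha,\beta)$, where $(\alpha,\beta)$ ranges over a neighborhood of $(0,0)$. For these planes $\lambda=-\alpha/\beta$. Let $\alpha$ turn once around $0$ with $\beta\neq0$ fixed, and move this loop slightly off $\Delta$. It generates $\pi_1(\Lambda)$ and fixes a vanishing cycle up to sign. So some component is preserved by all of $\Pi$, which proves the claim.

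For very general $X$, a nonzero abelian subvariety of $\mathcal B$ extends over a finite cover of an open subset of $\Lambda$. So its homology $Y'\subset Y$ is stable under a subgroup of finite index in $\Pi$. This subgroup contains a power of every Picard-Lefschetz transformation. Hence $Y'$ contains every vanishing cycle which is not orthogonal to it. There is such a cycle, since the intersection form on $Y$ is nondegenerate. By connectedness, $Y'=Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tD}]
(1) The minimum $p$ exists by \eqref{taylor}. The functions $u_\pm,v_\pm$ are holomorphic near the origin of $\C^3$, where they take the values $(\pm\sqrt{s_0},0)$. These are regular points of $v^2-f(u)$, since $f'(\pm\sqrt{s_0})=80(1-\sqrt5)$. So both maps $(u_\pm,v_\pm)$ send the small ovals around $p$ into discs of $C_t$. By \eqref{trace}, $I\equiv0$.

(2) Let $X$ be a very general plane section of $S$, and let $\varphi\colon X\to\cA_t$ be the natural map, which is birational onto its image. Suppose that $\psi\colon X\to X''$ has degree greater than one and that $X''$ has positive genus. By the Riemann-Hurwitz formula, this genus is at most $5$. By Lemmas~\ref{surface} and \ref{simple}, $\psi^*H^1(X'')=\varphi^*H^1(\cA_t)$. So a nonzero multiple of $\varphi$ is constant on the fibers of $\psi$. It follows that $\varphi(X)$ is invariant under translation by some torsion point $\tau\ne0$.

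For a fixed $\tau$, this fails for a general plane. Indeed, identify $S$ with $\cA_t$ birationally; then a general plane through a general point $P$ does not contain $P+\tau$. There are only countably many $\tau$, so $\psi$ does not exist.

Hence (2) holds for some algebraically independent quadruple $(a,b,c,t)$. All such quadruples are conjugate under automorphisms of $\C$ over $\overline\Q$, so it holds for all of them.

(3) Suppose that $\omega$ is such a sum, and pass to a cover on which all the terms are single-valued. The periods of a form of the first kind are zero. Those of a form of the second kind are constant multiples of $\phi(t)$. By (2), a form of the third kind restricts on $X_t$ to a pull-back from a curve of genus zero, so its periods are sums of residues. Therefore every period of $\omega$ is an algebraic function of $t$.

On the other hand, $H_1(X_t,\Q)\to H_1(\cA_t,\Q)=H_1(C_t,\Q)$ is surjective. By \eqref{trace}, every period of $v\,du$ on $C_t$ is then a rational multiple of a period of $\omega$. The curve $C_{64}$ is irreducible with two nodes, so its vanishing cycles $\delta_1,\delta_2$ are independent. Take a cycle $\delta$ with $\langle\delta,\delta_1\rangle=1$ and $\langle\delta,\delta_2\rangle=0$. Each turn around $t=64$ adds $\pm\int_{\delta_1}v\,du\not\equiv0$ to $\int_\delta v\,du$. So this period is not algebraic, a contradiction.
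\end{proof}

\end{document}
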